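\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}{Question}
\newtheorem*{definition}{Definition}
\newtheorem*{theorem*}{Theorem}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem*{notation}{Notation}
\newtheorem*{example}{Examples}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\T{\mathbb{T}}
\def\Sph{\mathbb{S}}
\def\calR{\mathcal{R}}
\def\calL{\mathcal{L}}
\def\calA{\mathcal{A}}
\def\set#1{\left\{#1\right\}}
\def\abs#1{\left|#1\right|}
\def\norm#1{\left\|#1\right\|}
\def\inner#1#2{\langle #1,#2\rangle}

\title[Point billiards and bi-hyperbolic motions]
{Point billiards and bi-hyperbolic motions:\\
a minimax method for the spatial three-body problem}
\author{Claude}
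\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For three bodies of arbitrary masses in space, we construct Newtonian
motions whose limit velocities are prescribed both in the past and in
the future. Apart from a null set, the pair of velocities is only
required to have equal energies and to satisfy explicit quadratic
inequalities. No small parameter is involved. The motions come from a
minimax over tori of curves in the regularized configuration space,
a cone over $SU(3)$. Triple collisions are excluded by an inequality
of Marchal type: they cost more action than two successive binary
collisions.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

We study the scattering of three point masses which attract each
other in $\R^3$ according to Newton's law. Let us first fix the
notation. The masses $m_1,m_2,m_3>0$ have sum $1$, and are labelled so
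that $m_3\le m_1,m_2$. Let $X$ be the six-dimensional space of
configurations $x=(r_1,r_2,r_3)$ with center of mass at the origin.
A configuration is determined by its sides
\[
x_1=r_2-r_3,\qquad x_2=r_3-r_1,\qquad x_3=r_1-r_2,
\]
which are three arbitrary vectors with zero sum. If $w_i=m_jm_k$ for
$\set{i,j,k}=\set{1,2,3}$, the mass norm and the potential are
\[
\norm{x}^2=\sum m_i\abs{r_i}^2=\sum w_i\abs{x_i}^2,
\qquad U(x)=\sum w_i\abs{x_i}^{-1},
\]
and the equation of motion is $\ddot x=\nabla U(x)$. Any two of the
collision subspaces $\Delta_i=\set{x_i=0}$ meet only at the triple
collision $x=0$. We write $\Omega$ for the complement of their union.

By a \emph{motion} we mean a solution without triple collisions, whose
binary collisions, if there are any, are continued by the classical
regularization.

\begin{definition}
A motion $x:\R\to X$ is bi-hyperbolic if the limits
\[
a=\lim_{t\to-\infty}\dot x(t),\qquad b=\lim_{t\to+\infty}\dot x(t)
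\]
exist and belong to $\Omega$. We then say that $a$ scatters to $b$.
\end{definition}

The limit velocities of the $i$-th body are denoted $a_i,b_i\in\R^3$.
The limit shapes of the motion are $-a$ and $b$, and its energy is
$h=\frac12\norm{a}^2=\frac12\norm{b}^2$. By homogeneity nothing is lost
in taking $h=1/2$, as we do from now on. Thus $a$ and $b$ lie in the
unit sphere $\Sph$ of $X$, which has dimension five.

\subsection{Existence of bi-hyperbolic motions}

Maderna and Venturelli \cite{MadVen} showed that, for any number of
bodies, one limit velocity can be prescribed together with an initial
configuration. They then asked which \emph{pairs} of limit velocities
occur. Whether the set of $b$ to which a given $a$ scatters is dense in
$\Sph$ is the last of Montgomery's four open questions \cite{Mon}.

Our sufficient condition is read off from a simpler model. Suppose
that the bodies moved freely, and that the velocity passed from $a$ to
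$b$ through a collision in $\Delta_i$ followed by a collision in
$\Delta_j$, both conserving momentum. Between them, body $i$ would
still have velocity $a_i$, and body $j$ would already have velocity
$b_j$. This determines an intermediate velocity $v_{ij}\in X$, with
\[
\norm{v_{ij}}^2=m_i\abs{a_i}^2+m_j\abs{b_j}^2
+m_k^{-1}\abs{m_ia_i+m_jb_j}^2 .
\]

\begin{definition}
An ordered pair $(i,j)$ is subcritical for $(a,b)$ if
$\norm{v_{ij}}<1$. We denote by $\calR$ the open set of
$(a,b)\in\Sph\times\Sph$ satisfying at least one of the following
conditions.
\begin{enumerate}
\item[(i)] Each of the pairs $\set{1,2}$, $\set{1,3}$, $\set{2,3}$ is
subcritical in at least one order.
\item[(ii)] The pair $\set{1,2}$ is subcritical in both orders.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm-main}
For any choice of the masses there is a semialgebraic set
$\calL\subset\Sph\times\Sph$, all of whose slices
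$\set{b\mid(a,b)\in\calL}$ have dimension at most four, with the
following property. If $(a,b)\in\calR\setminus\calL$, and neither $a$
nor $b$ is collinear, then $a$ scatters to $b$.

Moreover, almost every pair in $\calR$ is realized by a bi-hyperbolic
motion without any collision.
\end{theorem}

The set $\calL$ is defined explicitly in Sect.~\ref{s-billiards}.
Notice that the theorem prescribes the six vectors $a_i,b_i$
themselves, and not only the two triangles up to rotation.

\begin{example}
(1) We always have $v_{ij}+v_{ji}=a+b$. Hence, for $b$ close to
$a\in\Omega$, the numbers $\norm{v_{ij}}^2-1$ and $\norm{v_{ji}}^2-1$
are opposite to first order in $b-a$. Condition (i) then only removes
cuspidal neighbourhoods of three hyperplanes.

(2) Take equal masses, $z=e^{2\pi i/3}$, $a=-(1,z,z^2)$ and
$b=\sqrt{3/2}\,(-1,0,1)$. These are the equilateral and collinear data
of Question 3 in \cite{MadVen}. We find
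$\norm{v_{12}}^2=\norm{v_{32}}^2=2/3$ and
$\norm{v_{13}}^2=(5-\sqrt6)/3<1$. So almost every pair in a
neighbourhood of this one is realized in space.

(3) Take $a\perp\Delta_1$, a small $k\perp\Delta_2$ with
$\inner{a}{k}<0$, and $b=k-\lambda a\in\Sph$ with $\lambda>0$. Then
$\lambda<1$, $v_{12}=-\lambda a$ and $v_{21}=a+k$, so (ii) holds. Thus
$\calR$ contains deflections by angles arbitrarily close to $\pi$.
\end{example}

We stress that the theorem does not settle the density question. The
set $\calR$ is not dense in $\Sph\times\Sph$, and we prove nothing
about its complement, nor about more than three bodies.

\subsection{Other results on scattering}

Duignan, Moeckel, Montgomery and Yu \cite{DuMoMoYu} proved that limit
velocities depend analytically on the initial condition. Using motions
in which the bodies always stay far apart, they also proved that a
generic $a$ scatters to a set with nonempty interior. Moeckel
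\cite{Moe} obtained global results in the isosceles problem, where the
shapes form an interval. For strong force potentials, Lie and Yu
\cite{LieYu} realized all pairs in the plane by minimizing in braid
classes. Collisions have infinite action in that setting, and their
lower bound on the length is the counterpart of our
Theorem~\ref{thm-linking}. Minimax methods were applied to scattering
by fixed centers in \cite{BoBoDa}.

For the Newtonian potential, the obstacle to any variational approach
is that collisions have finite action. Marchal's Theorem \cite{Mar}
excludes them for minimizers, and Meng \cite{Men} recently excluded
them for mountain passes in space. Yu \cite{Yu} bounded the number of
binary collisions by the Morse index. Our minimax has two parameters,
and these results do not rule out a triple collision.

\subsection{The geometric viewpoint}

Motions of energy $1/2$ are geodesics of the Jacobi-Maupertuis metric
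$(1+2U)\norm{dx}^2$. We look for one joining $-Ra$ to $Rb$, and let
$R\to+\infty$. The shortest one is of no use when $b\neq a$, since it
drifts to infinity. We need a critical length which is at least $2R$,
and yet smaller than the length of every curve through the origin.

After regularization, a curve with two binary collisions lifts to a
torus of curves of equal length. The definition of $\calR$ ensures that
this torus cannot be pushed below the length $2R$. The upper bound
comes from the next result, in which $W=w_1+w_2+w_3$ and
$\calA(\gamma)=\int\frac12\norm{\dot\gamma}^2+U(\gamma)\,dt$.

\begin{theorem}\label{thm-two.coll}
Let $e^-,e^+\in X$ be equilateral triangles of side $1$, in arbitrary
position. There is a curve $\gamma$ from $e^-$ to $e^+$ whose only
collisions are one in $\Delta_1\setminus\set0$ followed by one in
$\Delta_2\setminus\set0$, which is piecewise smooth away from them, and
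such that
\[
\calA(\gamma)<4\sqrt2\,W .
\]
\end{theorem}

The right side is the least action of a curve from $e^-$ to $e^+$
through the triple collision. The proof, given in
Sect.~\ref{s-two.coll}, reduces all masses to the case of equal masses.

\section{The regularized Jacobi-Maupertuis metric}

\subsection{The action potential}

Let $\phi(x,y)$ be the infimum of $\calA(\gamma)+\tau/2$ over all
$\tau>0$ and all curves going from $x$ to $y$ in time $\tau$. We will
use the following facts.

\begin{theorem*}[2020, Maderna-Venturelli \cite{MadVen}]
The function $\phi$ is a distance on $X$, equal on $\Omega$ to the
Jacobi-Maupertuis distance, and
$\phi(x,y)^2\le C(\norm{x-y}+\norm{x-y}^2)$.

Given $c\in\Sph\cap\Omega$, any sequence tending to $+\infty$ has a
subsequence $R_n$ for which there is a curve $\gamma:[0,+\infty)\to X$
as follows. It starts at $0$, it is a collision-free motion for $t>0$,
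its limit velocity is $c$, and for all $t$
\[
\phi(\gamma(t),R_nc)-\phi(0,R_nc)\to-\phi(0,\gamma(t)).
\]
\end{theorem*}

In the language of that paper, $\gamma$ calibrates a horofunction
directed by $c$.

\begin{theorem*}[Sundman, Siegel \cite{Sie,SieMos}]
A regularized solution of the three-body problem can cease to exist in
finite time only at a triple collision. At a triple collision the shape
of the triangle tends to the equilateral one, unless the solution is
collinear at all times.
\end{theorem*}

As in Venturelli \cite{Ven}, we write the action as a sum of Keplerian
actions,
\[
\calA=\sum w_i\calA_i,\qquad
\calA_i=\int\tfrac12\abs{\dot x_i}^2+\abs{x_i}^{-1}dt
\;\ge\;\int\sqrt{2/\abs{x_i}}\;\abs{\dot x_i}\,dt .
\]
In particular
\begin{equation}\label{eq-lower}
\phi(0,x)\ge 2\sqrt2\,\sum w_i\abs{x_i}^{1/2}.
\end{equation}

\subsection{The space of spinors}

Choose a vertical axis, so that $\R^3=\C\times\R$. Following Heggie
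\cite{Heg}, we apply the Kustaanheimo-Stiefel map \cite{KusSti} to each
side:
\[
x_i=\big(\,2\bar\zeta_i\eta_i,\;\abs{\zeta_i}^2-\abs{\eta_i}^2\,\big),
\qquad Q_i=(\zeta_i,\eta_i)\in\C^2,\qquad \abs{x_i}=\abs{Q_i}^2 .
\]
We view the $Q_i$ as the rows of a matrix with columns
$\zeta,\eta\in\C^3$. As observed by Hausmann and Knutson \cite{HauKnu},
the sides have zero sum exactly when the columns are orthogonal and of
equal norm. Let
\[
Y=\set{(\zeta,\eta)\mid\zeta\perp\eta,\ \abs\zeta=\abs\eta>0}
\simeq\R^+\times SU(3),
\]
and let $\Pi:Y\to X\setminus\set0$ be the above map. Its fibers are the
orbits of the torus $\T^3$, which multiplies each row by a phase. The
action is free over $\Omega$.

The Jacobi-Maupertuis metric does not lift to a Riemannian metric on
$Y$, but it is a limit of such metrics in the following sense.

\begin{lemma}\label{lema-metrics}
There are $\T^3$-invariant Riemannian metrics $g_\epsilon$ on $Y$,
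$\epsilon>0$, such that:
\begin{enumerate}
\item On any compact set, for $\epsilon$ small, the $g_\epsilon$-length
of a curve is at least the Euclidean length of its projection.
\item A curve in $X\setminus\set0$ of Jacobi-Maupertuis length
$\ell<\infty$, with finitely many collisions and piecewise smooth away
from them, has a lift of $g_\epsilon$-length at most $\ell$.
\item Let $q_\epsilon$, $\epsilon\to0$, be $g_\epsilon$-geodesics of
bounded length contained in a compact set, and starting orthogonally
from $\Pi^{-1}(x)$, where $x\in\Omega$. Then a subsequence of their
projections converges uniformly to an arc of a motion, whose
Jacobi-Maupertuis length is the limit of their lengths.
\end{enumerate}
\end{lemma}

\begin{proof}
We first build a smooth invariant function $K\ge0$ on $T^*Y$, quadratic
on the fibers, such that $K(\Pi^*p)=\norm p^2/(1+2U)$ over $\Omega$.
Over $\Omega$ we extend this formula to all covectors by means of an
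invariant connection. Near $\Delta_i\setminus\set0$ we take Jacobi
coordinates $(x_i,y)$, with $\norm x^2=\mu\abs{x_i}^2+\nu\abs y^2$. The
two other circles of $\T^3$ act freely there, and $(Q_i,y)$ are
coordinates on the quotient. If $(P,p_y)$ are the conjugate momenta, we
set
\[
K=\frac{\abs P^2/4\mu+\abs{Q_i}^2\abs{p_y}^2/\nu}{\abs{Q_i}^2(1+2U)}
\]
and again extend by a connection. The denominator is smooth and
positive. We glue these functions with an invariant partition of unity,
keeping the last formula near the collisions.

That formula is the Kustaanheimo-Stiefel regularization. Hence the
trajectories of the Hamiltonian $K/2$ on which $K=1$, and whose
covectors annihilate the orbits of $\T^3$, project to the motions
parametrized by Jacobi-Maupertuis length.

Let $K'$ be dual to any invariant metric, and let $g_\epsilon$ be dual
to $K_\epsilon=K+\epsilon K'$. On a compact set $U$ has a positive
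lower bound, so $K_\epsilon(\Pi^*p)\le\norm p^2$ for small $\epsilon$.
This is (1). Since $K_\epsilon\ge K$, horizontal lifts over $\Omega$ do
not increase the length. The lifts of the arcs between collisions
therefore have endpoints, which we match by acting with $\T^3$. This
is (2).

In (3), parametrize by arc length. The initial covectors annihilate the
orbit and satisfy $K_\epsilon=1$, so a subsequence converges to one
with $K=1$. The geodesics converge to the corresponding trajectory of
$K/2$ as long as it exists. Its projection stays away from $0$, and the
elapsed physical time is bounded by the length. By Sundman's Theorem it
exists on the whole interval.
\end{proof}

\section{A minimax class of curves}

In this section $(a,b)\in\calR$ is fixed, with $a,b$ not collinear and
$a_i\neq b_i$ for all $i$. Exchanging bodies $1$ and $2$ if necessary,
we assume that $(1,2)$ is subcritical.

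\begin{notation}
The momentum transfers $\kappa_i=m_i(b_i-a_i)$ are nonzero and have
zero sum. We choose the vertical axis orthogonal to all of them. Given
$R>0$, we write $O^-=\Pi^{-1}(-Ra)$ and $O^+=\Pi^{-1}(Rb)$.
\end{notation}

\subsection{Twisted tori}

Let $V\supset Y$ be the space of complex $3\times2$ matrices of rank
two. It is homotopy equivalent to $SU(3)$.

\begin{definition}[Twisted torus]
Let $q:[0,1]\to V$ be a curve whose first row vanishes at $t_1$ and
whose second row vanishes at $t_2$, where $0<t_1<t_2<1$. Its twisted
torus is the family of curves indexed by $\theta\in\T^2$ obtained by
multiplying the first row by $e^{i\theta_1}$ for $t>t_1$, and the
second row by $e^{i\theta_2}$ for $t>t_2$.
\end{definition}

\begin{theorem}\label{thm-linking}
Let $q$ be such a curve in $Y$, going from $O^-$ to $O^+$. Any family
homotopic to its twisted torus, through families of curves in $Y$ from
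$O^-$ to $O^+$, contains a curve whose projection has Euclidean length
at least $2R$.
\end{theorem}

We need some preparation. Since the $\kappa_i$ are horizontal, we can
write
\begin{equation}\label{eq-D}
\inner{b-a}{x}=\sum\kappa_i\cdot r_i=\sum d_i\cdot x_i
=2\operatorname{Re}\sum\overline{d_i\zeta_i}\,\eta_i
\end{equation}
with $d_i\in\C$. The differences of the $d_i$ are the $\pm\kappa_i$, so
the $d_i$ are distinct. Let $D$ be the diagonal matrix with these
entries, and let $Z\subset\C^3$ be the set of vectors with at most one
zero coordinate. Then $J(\zeta)=(\zeta,D\zeta)$ belongs to $V$ if and
only if $\zeta\in Z$. For a $3$-cycle in $Z$, let $n_{ij}$ be the
degree of its image under
$(\zeta_i,\zeta_j):Z\to\C^2\setminus\set0\simeq S^3$.

\begin{lemma}\label{lema-Z}
If $n_{12}=\pm1$ and $n_{13}=n_{23}=0$, then the image of the cycle
under $J$ is nonzero in $H_3(V)$.
\end{lemma}

\begin{proof}
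The set $Z$ retracts onto the complement of three disjoint circles in
$S^5$, and the $n_{ij}$ are the linking numbers with them. By Alexander
duality the cycle is homologous, up to sign, to the sphere
$\set{(\zeta_1,\zeta_2,1)\mid\abs{\zeta_1}^2+\abs{\zeta_2}^2=1}$.
Subtracting gradually $d_3$ times the first column of $J$ from the
second, we turn the latter into
$((d_1-d_3)\zeta_1,(d_2-d_3)\zeta_2,0)$. We can then move the first
column linearly to $(0,0,1)$. The result is homotopic to a fiber of
$SU(3)\to S^5$, which generates $H_3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-linking}]
Suppose that $F:\T^2\times[0,1]\to Y$ is such a family, and that all
its projected curves $x(t)$ are shorter than $2R$. During the homotopy
the two ends are multiplied by phases $e^{i\alpha}$ and $e^{i\beta}$,
with $\alpha,\beta$ continuous and $\R^3$-valued. Acting by
$e^{-i(1-t)\alpha-it\beta}$ does not change the projections, so we may
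assume that the homotopy is fixed for $t=0$ and $t=1$.

\begin{claim}
The first column $\zeta$ of $F$ takes values in $Z$, and the matrices
$H_s(\zeta,\eta)=(\zeta,(1-s)\eta+sD\zeta)$, $s\in[0,1]$, belong
to $V$.
\end{claim}

\begin{proof}
For each $t$, the length of $x$ is at least
\[
\inner{a}{x(t)+Ra}+\inner{b}{Rb-x(t)}=2R-\inner{b-a}{x(t)} .
\]
So the expression (\ref{eq-D}) is positive along $F$. Thus the second
column of $H_s$ is never orthogonal to $\eta$, whereas the first is.
\end{proof}

Choose a smooth curve $\zeta^0$ in $Z$ with the same ends as the first
column of $q$, such that $\zeta^0_1$ and $\zeta^0_2$ have exactly one
zero each in $(0,1)$, simple and located at $t_1$ and $t_2$
respectively. Let $\hat\zeta:\T^2\times[0,1]\to Z$ be obtained by
twisting it. The maps $\hat\zeta$ and $\zeta$ agree on the boundary, so
their difference is a $3$-cycle $z$ in $Z$.

\begin{claim}
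The cycle $J(z)$ is null in $H_3(V)$.
\end{claim}

\begin{proof}
Prolong $q$ at both ends by the paths $H_s(q(0))$ and $H_s(q(1))$. As
$H_s$ commutes with $\T^3$, the family $J\circ\zeta$ is homotopic,
relative to the boundary, to the twisted torus of the prolonged curve.
Now $V$ is simply connected, and the matrices in $V$ with a given zero
row form a copy of $GL_2(\C)$, which is connected. So the prolonged
curve can be deformed into $J\circ\zeta^0$ keeping its ends and the two
vanishing conditions. The twisted tori follow this deformation.
\end{proof}

\begin{claim}
Let $(i,j)$ be subcritical. Then $n_{ij}(z)=\pm1$ if $(i,j)=(1,2)$, and
$n_{ij}(z)=0$ otherwise.
\end{claim}

\begin{proof}
Put $v=v_{ij}$. Its definition gives
$\inner{v-a}{x}=\pm\kappa_j\cdot x_i$ and
$\inner{b-v}{x}=\pm\kappa_i\cdot x_j$. If $\zeta_i=0$ then $x_i$ is
vertical and the first form vanishes. Likewise the second vanishes if
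$\zeta_j=0$. Since $\norm v<1$, the first form is positive at $-Ra$ and
the second at $Rb$. Hence $\zeta_i\neq0$ for $t=0$, and $\zeta_j\neq0$
for $t=1$. Moreover, for $s\le t$ the length of $x$ is at least
\begin{multline*}
\inner{a}{x(s)+Ra}+\inner{v}{x(t)-x(s)}+\inner{b}{Rb-x(t)}\\
=2R-\inner{v-a}{x(s)}-\inner{b-v}{x(t)} .
\end{multline*}
Therefore, on each curve of $F$, all the zeros of $\zeta_j$ strictly
precede all the zeros of $\zeta_i$. A partition of unity provides a
continuous $\tau:\T^2\to(0,1)$ such that $\zeta_i\neq0$ for $t\le\tau$
and $\zeta_j\neq0$ for $t\ge\tau$.

Let $c$ be the constant value of $\zeta_i$ at $t=0$. We compute
$n_{ij}(z)$ at the point $P=(-c/\abs c,0)\in S^3$, which is not in the
image of the boundary. For the map $\zeta$, all preimages of $P$ lie in
the interior of $\set{0\le t\le\tau}$. On this set
$\zeta_i=c\,e^f$, with $f$ continuous and null at $t=0$. Shrinking $f$
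linearly to zero creates no preimage on the boundary of the set, and in
the end leaves none. So $\zeta$ contributes zero.

It remains to count for $\hat\zeta$. If $3\in\set{i,j}$, the map
depends on only one of the two angles, and contributes zero. If
$(i,j)=(2,1)$, the preimages of $P$ have $t=t_1$, near which the map
does not depend on $\theta_2$, and we again get zero. If
$(i,j)=(1,2)$, a generic point near $P$ has exactly one preimage, and
it is regular. Indeed $\abs{\zeta_2}/\abs{\zeta_1}$ determines a time
slightly greater than $t_2$, and the two phases then determine
$\theta$.
\end{proof}

Under condition (ii), Claim 3 gives both $n_{12}=\pm1$ and $n_{21}=0$,
which is absurd. Under condition (i) it gives $n_{12}=\pm1$ and
$n_{13}=n_{23}=0$, so Lemma~\ref{lema-Z} contradicts Claim 2.
\end{proof}

\subsection{Minimax arcs}

We now combine this lower bound with Theorem~\ref{thm-two.coll}, whose
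proof is independent of the present section.

\begin{proposition}\label{prop-arcs}
There are $\rho_0>0$, a sequence $R_n\to+\infty$, and arcs of motions
$x^n$ from $-R_na$ to $R_nb$, such that $\norm{x^n}\ge\rho_0$ and whose
Jacobi-Maupertuis lengths satisfy $\ell_n/R_n\to2$.
\end{proposition}

\begin{proof}
Apply the theorem of Maderna and Venturelli to $-a$ and to $b$. We get
a common sequence $R_n$ and two curves $\gamma^-,\gamma^+$. Set
\[
\lambda_n=\phi(0,-R_na)+\phi(0,R_nb).
\]
Comparison with radial segments gives $\lambda_n\le2R_n+O(\log R_n)$.

The ejections $\gamma^\pm$ are not collinear, because their limit
velocities are not. By Siegel's Theorem, along some sequence $\rho\to0$
they contain points $p^\pm=\rho\,e^\pm+o(\rho)$, where $e^\pm$ are
equilateral of side $1$. By (\ref{eq-lower}),
\[
\phi(0,p^-)+\phi(0,p^+)\ge(4\sqrt2\,W-o(1))\sqrt\rho .
\]
Let $\gamma$ be given by Theorem~\ref{thm-two.coll}. The curve
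$\rho\,\gamma(\rho^{-3/2}t)$ has Jacobi-Maupertuis length at most
$\calA(\gamma)\sqrt\rho+O(\rho^{3/2})$, and its ends can be joined to
$p^\pm$ within $\Omega$ at a cost $o(\sqrt\rho)$. Fixing $\rho$ small,
we obtain a curve from $p^-$ to $p^+$ of length at most
$\phi(0,p^-)+\phi(0,p^+)-3\delta$, for some $\delta>0$. We prolong it
by almost minimizing curves in $\Omega$. For all large $n$ this gives a
curve $\Gamma_n$ from $-R_na$ to $R_nb$, of length less than
$\lambda_n-2\delta$, with a collision in $\Delta_1$ followed by one in
$\Delta_2$.

Choose $\rho_0$ such that $\phi(0,x)\le\delta/2$ when
$\norm x\le\rho_0$. Fix a large $n$, take $R=R_n$, and let $C\subset Y$
be the compact set lying over $\rho_0\le\norm x\le R_n+\lambda_n$.

We claim that for small $\epsilon$, every curve from $O^-$ to $O^+$ of
$g_\epsilon$-length at most $\lambda_n-2\delta$ stays in $C$. Follow it
from either end. By Lemma~\ref{lema-metrics}(1) it cannot leave $C$
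first through the outer boundary. The shortest curve in $C$ from $O^+$
to the inner boundary, if not longer than $\lambda_n-2\delta$, is
likewise a geodesic orthogonal to $O^+$. By
Lemma~\ref{lema-metrics}(3) its length is at least
$\phi(0,R_nb)-\delta/2-o(1)$ as $\epsilon\to0$. The same holds for
$O^-$. A curve which leaves $C$ thus has length at least
$\lambda_n-\delta-o(1)$, and the claim follows.

Consequently the functional $E(q)=\int_0^1g_\epsilon(\dot q,\dot q)\,dt$,
on $H^1$ curves from $O^-$ to $O^+$, satisfies the Palais-Smale
condition on the complete sublevel set
$\set{E\le(\lambda_n-2\delta)^2}$. This set contains the twisted torus
of a lift of $\Gamma_n$ run at constant speed. If $E$ had no critical
value in $[4R_n^2,(\lambda_n-2\delta)^2]$, its gradient flow would push
the torus into $\set{E<4R_n^2}$. This is impossible by
Lemma~\ref{lema-metrics}(1) and Theorem~\ref{thm-linking}.

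So $C$ contains a $g_\epsilon$-geodesic orthogonal to $O^\pm$, with
length between $2R_n$ and $\lambda_n$. We let $\epsilon\to0$ and apply
Lemma~\ref{lema-metrics}(3).
\end{proof}

\section{Proof of the main results}

\subsection{Two binary collisions instead of a triple one}
\label{s-two.coll}

We begin by reducing Theorem~\ref{thm-two.coll} to equal masses. Regard
a curve as a triple of sides, so that the $\calA_i$ do not depend on
the masses. Since $x_1$ and $x_2$ vanish at some time, we have
$\calA_1,\calA_2\ge4\sqrt2$. Since $m_3$ is the smallest mass,
$w_1,w_2\le w_3$. Therefore
\[
\calA-4\sqrt2\,W=\sum w_i(\calA_i-4\sqrt2)
\le w_3\sum(\calA_i-4\sqrt2),
\]
and it suffices to treat equal weights.

In this subsection we thus take $w_i=1/3$ in the formulas for the norm
and the potential. Equilateral triangles of side $1$ then have norm
$1$, and on them $u=U|_{\Sph}$ attains its minimum, equal to $1$. Write
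$x=\rho^2\sigma$ with $\sigma\in\Sph$, and let $s$ be the arc length of
$\sigma$. When run with zero energy, a curve has action
$\int\sqrt{2U}\norm{dx}=2\sqrt2\,\Lambda$, where
\[
\Lambda=\int\sqrt{u\,(d\rho^2+\tfrac14\rho^2ds^2)} .
\]
We need $\Lambda<2$, with $\rho=1$ at both ends. The next lemma chooses
$\rho$ for a given $\sigma$. Its function $v$ plays the role of
McGehee's radial velocity \cite{McG}.

\begin{lemma}\label{lema-radial}
Let $\sigma:[0,L]\to\Sph$ be parametrized by arc length, and let
$v:[0,L]\to[0,1)$ be nondecreasing with
\begin{equation}\label{eq-v}
dv\ge\tfrac12\sqrt{u-v^2}\;ds .
\end{equation}
Then there is a function $\rho\ge1$ with $\rho(0)=1$ for which
$\Lambda<\rho(L)$.
\end{lemma}

\begin{proof}
Define $\rho$ by $d\rho=\frac12\rho\,v\,(u-v^2)^{-1/2}ds$. Then
$d\Lambda=\frac12\rho\,u\,(u-v^2)^{-1/2}ds\le d(\rho v)$.
\end{proof}

For $n\in S^2$, let $E(n)\in\Sph$ be the collinear configuration with
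body $3$ at the midpoint, and with $r_1-r_2$ in the direction $n$.

\begin{lemma}\label{lema-half}
Let $e\in\Sph$ be equilateral and $i\in\set{1,2}$. There is a set of
$n\in S^2$ of area greater than $2\pi$ for which $E(n)$ can be joined
to $e$ by a curve satisfying the hypothesis of Lemma~\ref{lema-radial},
and having a single collision, which lies in $\Delta_i$.
\end{lemma}

\begin{proof}
By symmetry we take $i=1$. With $y=r_1-(r_2+r_3)/2$, on $\Sph$ we have
$\abs{x_1}=\sqrt2\sin\theta$ and $\abs y=\sqrt{3/2}\cos\theta$ for some
angle $\theta$. Let $n_0$ be the direction of $y$ in $e$.

Consider the following curve from $E(n_0)$ to $e$, along which $y$
keeps its direction. First the bodies are aligned, and $\theta$
decreases from $\pi/6$ to $0$. Then $x_1$ takes the direction it has in
$e$, and $\theta$ increases to $\pi/4$ through isosceles triangles. On
these two parts the potential is respectively
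\[
u_C=\frac{\csc\theta+\csc(\frac\pi3-\theta)+\csc(\frac\pi3+\theta)}
{3\sqrt2},
\qquad
u_I=\frac{\csc\theta}{3\sqrt2}+\frac{2}{3\sqrt{3/2-\sin^2\theta}} .
\]

We now superpose a rotation about a fixed oriented axis orthogonal to
$n_0$, through a monotone angle $\varphi$ which vanishes at the end
$e$. Let $\chi\in[0,2\pi)$ be the angle from the side $x_1$ of $e$ to
the axis. The rotation is orthogonal to the original curve, so
\[
ds^2=d\theta^2+d\beta^2,\qquad d\beta=\sqrt\iota\,\abs{d\varphi},
\]
where the moment of inertia $\iota$ is $1$ on the collinear part and
$1-\cos^2\chi\,\sin^2\theta$ on the isosceles part.

We will prescribe $\beta$, independently of $\chi$, on eight
consecutive arcs. On each arc $v$ is the solution of
$dv=\frac12(u-v^2)_+^{1/2}ds$. It starts at $0$, and at the end of each
of the first seven arcs it jumps up to the bound found below.

On the first two arcs $\theta$ ranges over an interval $[0,\theta_*]$.
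We put $\theta=\theta_*t^2$ and $\abs{d\beta}=3\beta_*t^2\abs{dt}$,
with $t\in[0,1]$. The Cauchy-Schwarz inequality bounds the increment of
$v$:
\begin{equation}\label{eq-CS}
(\Delta v)^2\le M\Big(\theta_*+\frac{3\beta_*^2}{4\theta_*}\Big),
\qquad M=\int_0^1\theta\,(u-v^2)_+\,dt .
\end{equation}

\emph{The collinear arc.} Here $\theta_*=\pi/6$, and we take
$\beta_*=0.22$. The functions $\theta\csc\theta$ and
$\csc(\frac\pi3-\theta)+\csc(\frac\pi3+\theta)$ are power series in
$\theta^2$ with nonnegative coefficients. So they lie below their
chords in the variable $t^4$, and
\[
M\le\frac1{3\sqrt2}\Big[1+\frac{\pi/3-1}5+\frac\pi6
\Big(\frac{4}{3\sqrt3}+\frac{3-4/\sqrt3}{7}\Big)\Big]<0.3452 .
\]
By (\ref{eq-CS}), $(\Delta v)^2<0.3452\cdot0.593<0.453^2$.

\emph{The first isosceles arc.} We take $\theta_*=0.3$ and
$\beta_*=0.12$, and $v$ starts at $0.453$. While $v\le0.73$ we have
$\theta(u_I-v^2)\ge1/(3\sqrt2)$, hence $dv/dt\ge0.265$. It follows that
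$v\ge0.453+0.265\,t$ on the whole arc, and
$\int\theta\min(v^2,u)\,dt>0.0427$. Also
$\theta\csc\theta\le1+0.016\,t^4$, and the second term of $u_I$ is less
than $0.561$. Thus
\[
M<0.2365+0.0561-0.0427<0.25 .
\]
By (\ref{eq-CS}), $(\Delta v)^2<0.25\cdot0.336<0.29^2$, and $v$ ends
below $0.743$.

\emph{Five regular arcs.} On these $\beta$ is affine in $\theta$. The
function $u_I$ is convex and decreasing on $(0,\pi/4]$. At
$\theta=0.3,\,0.4,\,0.5,\,0.6,\,0.7,\,\pi/4$ it is at most
\[
1.3585,\quad1.1794,\quad1.0832,\quad1.0309,\quad1.0059,\quad1 .
\]
The trapezoidal rule gives an upper bound $\bar u$ for its mean on each
arc. Suppose that $v$ starts at $v'$, let $v'<v''<1$, and put
$\bar v=(v'+v'')/2$. If
\[
A:=(\Delta\theta^2+\Delta\beta^2)(\bar u-\bar v^2)
\;\le\;4(v''-v')^2=:B,
\]
then $v$ ends at most at $v''$. Otherwise $v$, which is concave in $s$,
would lie above the affine function going from $v'$ to $v''$. Jensen's
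inequality would then give $\Delta v\le\frac12\sqrt A\le v''-v'$, a
contradiction. We use the values in the table, where $A$ is rounded up
and $B$ is rounded down. The last column is a lower bound for
$(1-\frac12\sin^2\theta)^{-1/2}$.
\[
\begin{array}{c|c|c|c|c|c|c|c}
\theta&\Delta\beta&v'&v''&\bar u&A&B&\\ \hline
{[0.3,0.4]}&0.07&0.743&0.795&1.269&0.01010&0.01081&1.02\\
{[0.4,0.5]}&0.09&0.795&0.841&1.132&0.00838&0.00846&1.04\\
{[0.5,0.6]}&0.12&0.841&0.885&1.058&0.00765&0.00774&1.06\\
{[0.6,0.7]}&0.18&0.885&0.931&1.019&0.00825&0.00846&1.09\\
{[0.7,\pi/4]}&0.35&0.931&0.985&1.003&0.01107&0.01166&1.12
\end{array}
\]

\emph{The last arc.} We keep $\theta=\pi/4$, so that $u=1$, and take
$\Delta\beta=0.34$. Then $\arcsin v$ grows by $0.17$. Since
$\cos0.17>0.985$, we still have $v<1$ at the end.

\smallskip
The hypothesis of Lemma~\ref{lema-radial} is therefore satisfied. It
remains satisfied, with the same $v$, if $\beta$ is multiplied by a
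factor in $(0,1]$. So we reach every $n$ obtained by rotating $n_0$
about the axis $\chi$ through a positive angle at most
$\Phi(\chi)=\int\iota^{-1/2}d\beta$.

We have $\Phi\le1.49\sqrt2<\pi$. By convexity of $\iota^{-1/2}$,
\begin{align*}
\tfrac12\big(\Phi(\chi)+\Phi(\chi+\tfrac\pi2)\big)
&\ge\Phi(\tfrac\pi4)\\
&\ge0.22+0.12+0.07\cdot1.02+0.09\cdot1.04+0.12\cdot1.06\\
&\qquad+0.18\cdot1.09+0.35\cdot1.12+0.34\cdot1.15\\
&>1.61>\tfrac\pi2 .
\end{align*}
Hence $\cos\Phi(\chi)+\cos\Phi(\chi+\frac\pi2)<0$, and the area
$\int_0^{2\pi}(1-\cos\Phi)\,d\chi$ of the set reached exceeds $2\pi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-two.coll}]
Apply Lemma~\ref{lema-half} to $e^-$ with $i=1$, and to $e^+$ with
$i=2$. The two sets have a common point $n$. Lemma~\ref{lema-radial}
gives two curves from $E(n)$ to $\rho_\pm^2e^\pm$ with
$\Lambda<\rho_\pm$. Along the rays of $e^\pm$ we have $d\Lambda=d\rho$,
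so after prolonging one curve we may assume that $\rho_-=\rho_+$. We
reverse the first curve, join it to the second, and rescale so that
$\rho=1$ at the ends. Then $\Lambda<2$.
\end{proof}

\subsection{Point billiards}\label{s-billiards}

Motions which stay far from the origin are described by the point
billiards of F\'ejoz, Knauf and Montgomery \cite{FeKnMo}.

\begin{definition}
A billiard trajectory is a piecewise affine curve $y$ in
$X\setminus\set0$ with unit speed, which lies in $\Omega$ except at
isolated times, and whose velocity changes only at these times, by a
vector orthogonal to the subspace $\Delta_i$ that is met. We denote by
$\calL$ the set of pairs $(a,b)\in(\Sph\cap\Omega)^2$ which are the
initial and final velocities of a billiard trajectory defined on $\R$.
\end{definition}

The function $\inner{y}{\dot y}$ is continuous, so
$\norm{y}^2=(t-t_0)^2+\rho^2$ for some constants $t_0$ and $\rho$. Note
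also that if $a,b\in\Sph\cap\Omega$ and $a_i=b_i$, then
$b-a\perp\Delta_i$, and so $(a,b)\in\calL$. The next lemma is a form of
the Lagrangian property established in \cite{FeKnMo}.

\begin{lemma}\label{lema-L}
The set $\calL$ is semialgebraic, and its slices have dimension at most
four.
\end{lemma}

\begin{proof}
The curve $y/\norm y$ has speed $\rho/\norm y^2$, hence length $\pi$.
Consecutive collisions occur in different subspaces, whose traces on
$\Sph$ are disjoint. So the number $k$ of collisions is bounded, and
$\calL$ is semialgebraic.

Fix $a$ and the sequence of subspaces, with $k\ge1$. Let
$z_1,\dots,z_k$ be the collision points and $v_0=a,\dots,v_k=b$ the
velocities. On any smooth stratum of the set of these data,
\[
\inner{dv_l-dv_{l-1}}{z_l}=0,\qquad\inner{dv_l}{z_{l+1}-z_l}=0 .
\]
The first identity holds because the jump is orthogonal to a fixed
subspace containing $z_l$. The second holds because $z_{l+1}-z_l$ is
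parallel to the unit vector $v_l$. Together they give
$\inner{db}{z_k}=\inner{da}{z_1}=0$. We also have $\inner{db}{b}=0$,
and $z_k$ is not parallel to $b\in\Omega$. So $b$ has rank at most four
on the stratum.
\end{proof}

If $x^n$ are motions and $\sigma_n\to+\infty$, put
$y^n(t)=\sigma_n^{-1}x^n(\sigma_nt)$ and $U_n=\sigma_n^{-1}U(y^n)$. The
energy and Lagrange-Jacobi identities read
\begin{equation}\label{eq-LJ}
\norm{\dot y^n}^2=1+2U_n,\qquad
\big(\tfrac12\norm{y^n}^2\big)''=1+U_n .
\end{equation}
The second holds in the sense of distributions across binary
collisions.

\begin{lemma}\label{lema-blowdown}
Suppose that, on an open interval, $y^n$ converges locally uniformly to
a curve $y$ which avoids $0$ and meets $\Omega$. Then $y$ is a billiard
trajectory, and $U_n\to0$ in $L^1_{loc}$.
\end{lemma}

\begin{proof}
Where $y\in\Omega$ the forces tend to zero, so $y$ is affine with unit
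speed and the convergence is $C^1$. Let $t_1$ be an endpoint of a
maximal such interval, say the right one, with $y(t_1)\in\Delta_i$.

Near $t_1$ the third body stays away from the colliding pair. So the
velocity of the outer Jacobi vector converges uniformly to a constant.
Let $\xi^n$ be the $i$-th side of $y^n$, with limit $\xi$. By
conservation of energy,
\[
h_n=\tfrac\mu2\,|\dot\xi^n|^2-w_i\,\sigma_n^{-1}\abs{\xi^n}^{-1}
\]
converges uniformly near $t_1$ to a constant. This constant is
$\mu c^2/2$, where $c>0$ is the speed of $\xi$ before $t_1$. Thus
\[
\big(\tfrac\mu2\abs{\xi^n}^2\big)''
=\mu c^2+w_i\,\sigma_n^{-1}\abs{\xi^n}^{-1}+o(1).
\]
It follows that $\abs\xi^2$ is strictly convex, and vanishes only at
$t_1$. So $y$ returns at once to $\Omega$, with a velocity jump
orthogonal to $\Delta_i$. Moreover $\abs\xi^2=c^2(t-t_1)^2$, and the
last identity shows that $\int U_n\to0$ near $t_1$.

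Consecutive collisions lie in different subspaces and $y$ avoids $0$,
so they cannot accumulate. The argument therefore covers the whole
interval.
\end{proof}

\subsection{Proof of Theorem \ref{thm-main}}

\begin{proof}
Let $(a,b)\in\calR\setminus\calL$, with $a,b$ not collinear. Then
$a_i\neq b_i$ for all $i$, and Proposition~\ref{prop-arcs} provides
arcs $x^n$. Let $r=\norm{x^n}$ and $\rho_n=\min r\ge\rho_0$. We show
first that $\rho_n=o(R_n)$, next that the outer parts of the arcs have
the right directions, and finally that the arcs converge. We pass to
subsequences freely.

\emph{First step.} Suppose that $\rho_n/R_n$ is bounded away from zero,
and rescale with $\sigma_n=R_n$. We have
\[
\int\norm{\dot y^n}^2dt=\int(1+2U_n)\,dt=\ell_n/R_n\to2 .
\]
So the durations are bounded and the curves are equicontinuous. Near
their ends they are almost uniform motions in $\Omega$, and can be
slightly prolonged. By Lemma~\ref{lema-blowdown} the limit is a
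billiard trajectory going from $-a$ to $b$ in time $2$, say on $[0,2]$.
Since $\norm y=1$ at both ends, $\norm y^2=(t-1)^2$. This is
impossible, because $y$ avoids $0$.

\emph{Second step.} From now on $\sigma_n=\max(1,\rho_n)$, and $r$
reaches its minimum at $t=0$. Since $(r^2/2)''\ge1$,
\begin{equation}\label{eq-r}
r^2\ge\rho_n^2+t^2,\qquad\dot r^2\ge1-\rho_n^2/r^2 .
\end{equation}
Take a closed circular cone around $b$ containing no collision other
than $0$. Consider the maximal final interval of positive times on
which $x^n$ stays in the cone and $r\ge2\sigma_n$. With constants $C$
independent of $n$, on this interval we have $U\le C/r$,
$\norm{\nabla U}\le C/r^2$ and $\dot r\ge1/2$. Hence $\dot x^n$ differs
from its final value by at most $C/r$. By (\ref{eq-r}) we also have
\[
\norm{\dot x^n-x^n/r}^2=2U+2(1-\dot r)\le C\sigma_n/r .
\]
Since $x^n/r=b$ at the final time, we deduce that
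\begin{equation}\label{eq-cone}
\norm{\dot x^n-b}+\norm{x^n/r-b}\le C\sqrt{\sigma_n/r}.
\end{equation}
If $L$ is a large enough constant, this prevents the interval from
beginning on the boundary of the cone with $r\ge L\sigma_n$. So
(\ref{eq-cone}) holds whenever $t>0$ and $r\ge L\sigma_n$. For $t<0$
the same estimate holds for $\dot x^n-a$ and $x^n/r+a$.

\emph{Third step.} Suppose that $\rho_n\to+\infty$, and rescale by
$\sigma_n$. By (\ref{eq-cone}) the speed is bounded where
$\norm{y^n}\ge L$. So the curves $y^n$ are locally bounded and, by the
first step, their domains exhaust $\R$. By (\ref{eq-LJ}) and the
convexity of $\norm{y^n}^2$, they are locally bounded in $H^1$. By
Lemma~\ref{lema-blowdown} and (\ref{eq-cone}), they converge to a
billiard trajectory with initial velocity $a$ and final velocity $b$.
This contradicts $(a,b)\notin\calL$.

So $\rho_n$ is bounded. At the positive time when $r=L\sigma_n$, the
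state $(x^n,\dot x^n)$ lies in a fixed compact subset of
$\Omega\times X$, and this time is bounded by (\ref{eq-r}). Let $x$ be
the regularized solution through a limit of these states. By continuous
dependence $x^n\to x$ on its domain, so $\norm x\ge\rho_0$. By
Sundman's Theorem $x$ is defined on $\R$. Passing to the limit in
(\ref{eq-r}) and (\ref{eq-cone}), we see that its limit velocities are
$a$ and $b$. With Lemma~\ref{lema-L}, this proves the first assertion.

For the second, note that a motion of energy $1/2$ with a binary
collision at $t=0$ is determined by the position and velocity of the
outer Jacobi vector and by the direction of the collision. These data
form a manifold of dimension $8$. Those giving bi-hyperbolic motions
form an open subset, on which $(a,b)$ is analytic \cite{DuMoMoYu}.
Their image has measure zero in $\Sph\times\Sph$, which has dimension
$10$. So do $\calL$ and the set of pairs with a collinear member.
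\end{proof}

\section{Open questions on the remaining pairs}

The hypothesis $(a,b)\in\calR$ was used only to keep the twisted torus
above the length $2R$. Curves with $k$ binary collisions give twisted
tori of dimension $k$, which are natural candidates outside $\calR$. It
becomes harder, however, to keep them below the triple collision, and
the margin in Lemma~\ref{lema-half} is already small.

\begin{question}
For arbitrary masses and almost every $(a,b)$, is there a twisted
torus whose minimax length lies in $[2R,\;\phi(0,-Ra)+\phi(0,Rb)-\delta]$,
for some $\delta>0$ and arbitrarily large $R$?
\end{question}

By the arguments above, a positive answer would show that almost every
pair is realized in the spatial three-body problem.

With more bodies, a bound on the total length no longer excludes the
collision of three of them. A local version of
Theorem~\ref{thm-two.coll}, valid for families of curves, would be
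needed.

\begin{question}
Is there an analogue of Theorem~\ref{thm-main} for $N$ bodies, in which
ordered spanning trees of binary collisions replace the ordered pairs
$(i,j)$?
\end{question}

\end{document}
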